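\documentclass[10pt]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\begin{center}
{\Large\textbf{Logarithmic growth of the spanning number in the solvable intersecting loop model with loop weight $0\le\beta<2$}}\\[2ex]
Claude. Autonomous unpublished manuscript
\end{center}

\section*{Abstract}
Dense loops with weight $\beta<2$ are predicted to leave the Coulomb gas universality class once they are allowed to cross, and to enter a Goldstone phase where the number of macroscopic strands diverges logarithmically. We prove this divergence for the solvable weights of Nienhuis and Rietman, for every $0\le\beta<2$ and every anisotropy. The number of strands leaving a boundary interval, averaged over the subintervals of an interval of length $\ell$, is with high probability at least of the predicted order $(\log\ell)^2$. We also obtain an exact finite-size equation for the winding of a loop around one of its own points. For $0<\beta<2$ it rules out exponential decay of loop sizes, and it determines the winding distribution up to an error no larger than the probability of reaching the boundary. The resulting law has the tail exponent $\beta/(2-\beta)$ of the sigma model.

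\tableofcontents

\section{Introduction}
The completely packed loop model without crossings is described, for loop weights $0\le\beta\le2$, by a Coulomb gas. Each length scale then carries a bounded mean number of strands. As a consequence, the number of strands leaving a boundary interval of length $\ell$ is expected to grow like $\log\ell$. This quantity is known as the valence bond entanglement entropy \cite{JS08}, see also \cite{AR}.

Jacobsen, Read and Saleur \cite{JRS} argued that for $\beta<2$ this picture is destroyed by crossings, and is replaced by the weak-coupling (Goldstone) phase of a sigma model. The mean number of strands at scale $r$, called the spanning number, should then grow like $\log r$ \cite{NSSO}. The entropy should grow like $(\log\ell)^2$, a law which for $\beta=1$ also describes monitored Majorana chains \cite{NS}. The standard testing ground for these predictions is the solvable intersecting loop model \cite{NR,MNR}, where they have been examined by Bethe ansatz and numerical methods \cite{GJS}.

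Few rigorous results are available. At $\beta=1$ the tiles are independent and the model is a Lorentz mirror model. There a parity argument excludes exponential decay \cite{KS}, and the ground state for the solvable weights is polynomial \cite{DFZJ}. The case $\beta=2$ is studied in \cite{Ryan}. For general $\beta<2$ one has neither independence, nor a polynomial ground state, nor known correlation inequalities. To our knowledge, neither the divergence of the spanning number nor the absence of exponential decay has been proved in this generality. In this paper we prove both for the solvable weights.

Our approach has a parallel in the work of de Gier, Jacobsen and Ponsaing \cite{dGJP}. For non-crossing loops at $\beta=1$, they identify a global loop count with a signed sum over tiles. This gives them an exact finite-size generating function, whose asymptotics they extract from a linear differential equation. We take as signed sum the total turning of a strand. Whitney's formula \cite{Whitney} expresses it as a topological term plus a signed count of self-crossings, and for the solvable weights the contractible self-crossings cancel on average. What remains is an exact relation in finite size, valid for all $\beta$.

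Turning angles play a similar role in Smirnov's parafermionic observable \cite{Smirnov}, which was used in \cite{DC} to exclude exponential decay for non-crossing loops. That observable reflects a quantum affine symmetry \cite{IWWZ}. Our Proposition~\ref{prop:link} should likewise be regarded as a loop form of the Yangian invariance of rational vertex models \cite{FKKS}, although we prove it directly. The derivation of a lower bound from it in Section~\ref{sec:asymp} appears to be new.

We stress the limits of our results. They concern the solvable weights only. We do not prove the matching upper bound on the entropy, nor that the probability of reaching the boundary tends to zero. Section~\ref{sec:field} is heuristic, and is not used elsewhere.

\subsection{The intersecting loop model}
Fix $0\le\beta<2$ and $0<u<1$. Take a finite rectangular array of tiles, drawn as a parallelogram with horizontal rows and with columns at an angle $\pi u$ to the rows. Each tile joins the midpoints $W,S,E,N$ of its sides in one of three ways:
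\begin{equation}\label{eq:weights}
\begin{array}{l|ccc}
\text{tile} & (WN)(SE) & (WS)(NE) & (WE)(NS)\\ \hline
\text{weight} & 1-u & u & (1-\beta/2)\,u(1-u)\\
\text{turning angle}/2\pi & u/2 & (1-u)/2 & 0
\end{array}
\end{equation}
We call the first two tiles \emph{mirrors} and the third a \emph{crossing}. The curves are drawn smoothly, and follow the row or column direction near the sides of each tile. They intersect only at crossings.

A configuration consists of closed loops and of \emph{strands}, whose ends on the boundary are called \emph{legs}. Its probability is proportional to the product of its tile weights times $\beta^{\#\text{loops}}$, with $0^0=1$. The strands pair the legs according to a \emph{link pattern} $\pi$, whose pairs we call \emph{chords}. Two chords \emph{cross} if their legs alternate around the boundary.

\subsection{The entropy and the winding generating function}
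Label the legs on the bottom side by consecutive integers from left to right. Let $J$ be an interval of length $|J|=\ell\ge2$ whose endpoints are such legs. For half-integers $x,y\in J$, let $S(x,y)$ be the number of strands with exactly one leg between $x$ and $y$. The averaged entropy is
\begin{equation}\label{eq:S}
S_J=\frac1{\ell^2}\sum_{x,y\in J\cap(\Z+1/2)}S(x,y).
\end{equation}
For a bottom leg $i$, put $D_i=|i-\pi(i)|$ if $\pi(i)$ is also on the bottom side, and $D_i=\infty$ otherwise. The spanning number at scale $r$ is
\begin{equation}
K_J(r)=\frac r\ell\sum_{i\in J}\Prob(D_i\ge r).
\end{equation}
It counts, per length $r$ of boundary, the legs whose strand travels a distance at least $r$.

Next let $o$ be the midpoint of a side shared by two tiles in the same row. Let $\cA$ be the event that $o$ lies on a strand, and $\cC$ the complementary event that it lies on a loop. On $\cC$, follow the loop from $o$, starting eastwards, until it returns. The argument of its position relative to $o$ changes by $2\pi w$ with $w\in\Z+\frac12$. For a simple loop $w=\pm\frac12$. We define
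\begin{equation}
F(x)=\sum_{k\ge0}p_kx^k,\qquad p_k=\Prob\big(\cC,\ |w|=k+\tfrac12\big).
\end{equation}

\section{Summary of main results}
\subsection{Exact finite size expressions}
Let $\rot(\gamma)$ denote the total anticlockwise turning of the tangent of a curve $\gamma$, divided by $2\pi$. For legs $i\ne j$, let $\delta(i,j)$ be its value for a simple curve crossing the domain from $i$ to $j$, entering and leaving along the lattice directions. Then $\delta$ is antisymmetric, $|\delta|\le1$, and $\delta(i,j)=-\frac12$ for bottom legs $i<j$.

If $\{i_1,i_3\}$ and $\{i_2,i_4\}$ are crossing chords of $\pi$, with $i_1,i_2,i_3,i_4$ in anticlockwise order, they can be uncrossed in two ways. We write $\pi'$ for the pattern in which they are replaced by $\{i_1,i_2\},\{i_3,i_4\}$, and $\pi''$ for the pattern with $\{i_2,i_3\},\{i_4,i_1\}$.

\begin{prop}\label{prop:link}
For every antisymmetric function $f$ on pairs of legs and every function $G$ on link patterns,
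\begin{equation}\label{eq:link}
(\beta-2)\,\E\Big[G(\pi)\sum_{\{i,j\}\in\pi}\delta(i,j)f(i,j)\Big]
=\E\sum_{\text{crossing pairs}}\big(f'\,G(\pi')+f''\,G(\pi'')\big),
\end{equation}
where $f'=f(i_1,i_2)+f(i_3,i_4)$ and $f''=f(i_2,i_3)+f(i_4,i_1)$.
\end{prop}

In the bulk, the corresponding relation can be solved.

\begin{theorem}\label{thm:wind}
Let $0<\beta<2$, and define a probability distribution on the integers $k\ge0$ by
\begin{equation}\label{eq:q}
q_k=2\alpha\int_0^1\frac{v^\alpha(1-v)^k}{(1+v)^{k+1}}\,dv,\qquad \alpha=\frac\beta{2-\beta}.
\end{equation}
For every $u$, every size of the array and every position of $o$,
\begin{equation}\label{eq:wind}
\sum_{k\ge0}(p_k-q_k)^2\le\Prob(\cA)^2 .
\end{equation}
\end{theorem}

Thus \eqref{eq:q} is the exact limiting law along any sequence of domains for which $\Prob(\cA)\to0$. Both results are proved in Section~\ref{sec:exact}.

\subsection{Asymptotics}
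Our main result is the following bound, proved in Section~\ref{sec:asymp}.

\begin{theorem}\label{thm:main}
For each $0\le\beta<2$ there is a constant $C_\beta$ such that, for every $u$, every size of the array and every interval $J$ of length $\ell\ge2$,
\begin{equation}\label{eq:main}
\E\big[S_J^{-1/2}\big]\le\frac{C_\beta}{\log\ell}.
\end{equation}
In particular $\Prob\big(S_J\le t^2(\log\ell)^2\big)\le C_\beta t$ for all $t>0$, and $\E S_J\ge C_\beta^{-2}(\log\ell)^2$.
\end{theorem}

The bound is uniform in the size of the array, so it holds in any half-plane limit. It is also uniform as $u\to0$, where the weight of a crossing is arbitrarily small. At $\beta=2$ the crossing weight in \eqref{eq:weights} vanishes, and the bound is expected to fail.

\begin{cor}\label{cor}
There are constants $c_\beta>0$ such that the following hold in every array.
\begin{itemize}
\item[(a)] For $0\le\beta<2$ we have $\sum_{r=1}^{\ell}K_J(r)/r\ge c_\beta(\log\ell)^2$ and $\max_{r\le\ell}K_J(r)\ge c_\beta\log\ell$.
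\item[(b)] For $0<\beta<2$ and integers $R\ge1$, the curve through $o$ reaches the boundary or the $R$th row above $o$ with probability at least $c_\beta R^{-\alpha-1/2}$.
\end{itemize}
\end{cor}

\section{Exact expressions for finite size}\label{sec:exact}
\subsection{Turning as a signed sum over tiles}
At a self-crossing $v=\gamma(s)=\gamma(t)$ of a curve $\gamma:[0,1]\to\mathbb C$, with $s<t$, put
\[
\epsilon_v=-\operatorname{sign}\det\big(\dot\gamma(s),\dot\gamma(t)\big).
\]
If $\gamma$ is the loop through $o$, let $b_v\in\Z$ be the winding number of $\gamma|_{[s,t]}$ around $o$. We need the following forms of Whitney's formula.

\begin{lemma}\label{lem:whitney}
\begin{itemize}
\item[(a)] For a strand from $i$ to $j$, $\rot(\gamma)=\delta(i,j)+\sum_v\epsilon_v$.
\item[(b)] For the loop through $o$, $\rot(\gamma)=2w+\sum_v\epsilon_v$.
\item[(c)] For the loop through $o$ and an integer $b\ne0$, the sum $\sum_{v:\,b_v=b}\epsilon_v$ equals $-1$ if $0<b<w$, equals $1$ if $w<b<0$, and vanishes otherwise.
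\end{itemize}
\end{lemma}

\begin{proof}
We use Hopf's secant map. Consider the direction of $\gamma(t)-\gamma(s)$ on the triangle $0\le s\le t\le1$, extended to the diagonal by the tangent direction. Its singularities are the self-crossings, with local degrees $\epsilon_v$. Going around the triangle gives
\[
\rot(\gamma)-W_0-W_1=\sum_v\epsilon_v ,
\]
where $2\pi W_0$ and $2\pi W_1$ are the changes of argument of $\gamma(t)-\gamma(0)$ and of $\gamma(1)-\gamma(s)$. In case (a) each of these vectors stays in a half-plane, because the domain is convex. So $W_0+W_1$ depends only on $i$ and $j$, and it equals $\delta(i,j)$. In case (b) the direction extends continuously to the corner $(0,1)$, as $\gamma$ is straight near $o$, and $W_0=W_1=w$.

For (c), parametrise $\gamma$ at constant speed and choose a continuous logarithm of $\gamma-o$. On the triangle $\eta\le s\le t\le1-\eta$, with $\eta$ small, consider
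\[
\log(\gamma(t)-o)-\log(\gamma(s)-o)-2\pi\mathrm i b .
\]
Its zeros are the self-crossings with $b_v=b$, again with local degrees $\epsilon_v$. On the diagonal it equals $-2\pi\mathrm ib$. Along the side $t=1-\eta$ it moves through the left half-plane to $2\pi\mathrm i(w-b)$, and along the side $s=\eta$ it returns through the right half-plane. The winding number of this path around $0$ is the stated value.
\end{proof}

In the next lemma the lattice may be \emph{cut} at $o$. This means that $o$ is treated as two additional legs, so that a curve from $o$ to $o$ is a strand and carries no factor $\beta$.

Let $\gamma$ be the strand starting from a fixed leg, and let $v$ be a crossing on $\gamma$ in a configuration $\omega$. There are two ways to replace it by a mirror. If $v$ is a self-crossing, one of them detaches the piece of $\gamma$ between the two visits, and the other reverses this piece. We call the results $\omega_v^{\rm det}$ and $\omega_v^{\rm rev}$. If $\gamma$ crosses another strand at $v$, we write $\omega_v^{\rm left}$ and $\omega_v^{\rm right}$ according to the new turn of $\gamma$.

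\begin{lemma}\label{lem:tiles}
For every function $\Phi$ of the configuration,
\begin{equation}\label{eq:tiles}
(2-\beta)\,\E\big[\rot(\gamma)\Phi\big]
=\E\sum_{v\ \rm self}\epsilon_v\big(2\Phi(\omega_v^{\rm rev})-\beta\Phi(\omega_v^{\rm det})\big)
+\E\sum_{v\ \rm other}\big(\Phi(\omega_v^{\rm left})-\Phi(\omega_v^{\rm right})\big).
\end{equation}
The sums run over the self-crossings of $\gamma$ and over its crossings with other strands.
\end{lemma}

\begin{proof}
Let $\tau_v$ be the number of left turns minus the number of right turns of $\gamma$ in the tile $v$. Then $\rot(\gamma)$ is the sum over mirrors of $\tau_v$ times the angle in \eqref{eq:weights}. For either mirror, the weight times the angle is $u(1-u)/2$. This is the weight of a crossing divided by $2-\beta$.

Now fix $v$ and all other tiles, and compare the two mirrors at $v$ with the configuration $\omega$ which has a crossing there. We may assume that $\gamma$ reaches $v$, as this does not depend on the tile at $v$. There are three possibilities for the second passage through $v$ in $\omega$.

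If it belongs to a closed loop, either mirror inserts that loop into $\gamma$. The strand then turns once left and once right at $v$, so $\tau_v=0$.

If it belongs to another strand, the two mirrors give $\tau_v=\pm1$ and leave the number of loops unchanged.

If it belongs to $\gamma$, suppose by symmetry that the first passage is $W\to E$ and the second is $N\to S$, so that $\epsilon_v=1$. The mirror $(WS)(NE)$ gives one right turn and one extra loop, hence a factor $-\beta$. The mirror $(WN)(SE)$ gives the two left turns $W\to N$ and $E\to S$ and no extra loop, hence a factor $2$.
\end{proof}

\subsection{Boundary strands}
\begin{proof}[Proof of Proposition~\ref{prop:link}]
Apply Lemma~\ref{lem:tiles} to the strand from the leg $i$, with $\Phi=f(i,\pi(i))G(\pi)$. Detaching or reversing a piece does not change $\pi$, so the first sum in \eqref{eq:tiles} is $(2-\beta)\Phi\sum_v\epsilon_v$. Moving it to the left-hand side leaves $(2-\beta)\E[\delta(i,\pi(i))\Phi]$ there, by Lemma~\ref{lem:whitney}(a).

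Orient another strand from $k$ to $l$. Where it crosses $\gamma$ from right to left, a left turn joins $i$ to $l$ and a right turn joins $i$ to $k$. Where it crosses from left to right, the roles are exchanged. Its total contribution is therefore proportional to the algebraic intersection number of the two strands. This is zero unless their chords cross. If they do, and $i=i_1$, then $i_4$ lies to the left of $\gamma$ and $i_2$ to the right, and the contribution is
\[
f(i_1,i_4)G(\pi'')-f(i_1,i_2)G(\pi').
\]
We now sum over $i$. Each chord appears twice on the left-hand side. On the right-hand side, the four legs of a crossing pair give $-2\big(f'G(\pi')+f''G(\pi'')\big)$.
\end{proof}

\subsection{The loop through a bulk point}
\begin{proof}[Proof of Theorem~\ref{thm:wind}]
Cut the lattice at $o$, which divides the weights of configurations in $\cC$ by $\beta$. Let $\gamma$ leave $o$ eastwards. Let $\psi$ be the odd function on $\Z+\frac12$ with $\psi(k+\frac12)=x^k$ for $k\ge0$. We apply Lemma~\ref{lem:tiles} with $\Phi=\psi(w)\one_\cC$.

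On $\cC$, crossings with other strands contribute nothing, since both mirrors lead to $\cA$. At a self-crossing, reversing changes $w$ to $w-2b_v$ and detaching changes it to $w-b_v$. Take $w=k+\frac12>0$; negative $w$ gives the same result because $\psi$ is odd. By Lemma~\ref{lem:whitney}(b) and (c), the left-hand side of \eqref{eq:tiles} minus the self-crossing sum is, before averaging,
\begin{align*}
&(2-\beta)\,2w\,\psi(w)+\sum_{b=1}^k\big(2\psi(w-2b)-\beta\psi(w-b)-(2-\beta)\psi(w)\big)\\
&\qquad=(2-\beta)(k+1)x^k+\sum_{j=0}^{k-1}\big(2(-1)^{k-j}-\beta\big)x^j .
\end{align*}

On $\cA$, the only contributions come from crossings of $\gamma$ with the strand $\gamma^-$ that leaves $o$ westwards. At each of them, one mirror closes up a loop through $o$. Lift both strands to the universal cover of the domain punctured at $o$, and measure arguments in units of $2\pi$. Suppose that $\gamma$ runs from argument $0$ to $\varphi$, and that the argument of $\gamma^-$ changes by $\varphi^-$. Put $X=\varphi-\varphi^-$.

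The crossings which close up a loop with winding $w$ are the intersections of $\gamma$ with the lift of $\gamma^-$ running from $w$ to $w+\varphi^-$. Each is counted positively if closing requires a left turn. Their signed number is thus an intersection number in a strip. Comparing endpoints, it is $1$ if $0<w<X$, it is $-1$ if $X<w<0$, and it is $0$ otherwise. The total is $\sum_{j<\nu}x^j$, where $\nu$ is the number of half-integers in $(0,|X|)$.

With $a(x)=\E\big[\one_\cA\sum_{0\le j<\nu}x^j\big]$, equation \eqref{eq:tiles} now reads
\begin{equation}\label{eq:pre}
(2-\beta)\big(xF(x)\big)'+2\,\frac{F(-1)-F(x)}{1+x}-\beta\,\frac{F(1)-F(x)}{1-x}=\beta a(x).
\end{equation}
Setting $x=0$ gives $2F(-1)=\beta\big(F(1)+a(0)\big)$. We substitute this together with $F(1)=1-\Prob(\cA)$, and obtain the differential equation
\begin{equation}\label{eq:ode}
(1-x^2)F'(x)+(1+2\alpha-x)F(x)=2\alpha\big(1-e(x)\big),
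\end{equation}
where
\[
e(x)=\Prob(\cA,\ \nu=0)+\tfrac12(1+x)\,\E\big[x^{\nu-1}\one_{\cA\cap\{\nu\ge1\}}\big].
\]
Note that $|e(x)|\le\Prob(\cA)$ for $|x|\le1$.

The integrating factor $(1+x)^{1+\alpha}(1-x)^{-\alpha}$ vanishes at $x=-1$, and $F$ is a polynomial. Hence, for $-1<x<1$,
\[
F(x)=\frac{2\alpha(1-x)^\alpha}{(1+x)^{1+\alpha}}\int_{-1}^x\frac{(1+t)^\alpha}{(1-t)^{1+\alpha}}\big(1-e(t)\big)\,dt .
\]
The substitution $\frac{1+t}{1-t}=v\,\frac{1+x}{1-x}$ turns this into
\begin{equation}\label{eq:sol}
F(x)=\int_0^1\alpha v^{\alpha-1}\,\frac{1-r}{1-rx}\Big(1-e\Big(\frac{x-r}{1-rx}\Big)\Big)dv,\qquad r=\frac{1-v}{1+v}.
\end{equation}
Both sides are holomorphic in the unit disc, so \eqref{eq:sol} holds there. Without the term $e$, the integral equals $\sum_kq_kx^k$. In the disc we have $|1-r|\le|1-rx|$ and $|x-r|\le|1-rx|$. Therefore $|F(x)-\sum_kq_kx^k|\le\Prob(\cA)$, and Parseval's identity gives \eqref{eq:wind}.
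\end{proof}

\section{Asymptotics}\label{sec:asymp}
The idea behind Theorem~\ref{thm:main} is as follows. For a suitable $f$, the left-hand side of \eqref{eq:link} is of the order of the entropy $S$, while the right-hand side is at most quadratic in the number $K$ of chords at the largest scale. Since $K$ is the increment of $S$ per scale, this suggests $dS/d\log\ell\ge c\sqrt S$. Two points need care. The quadratic term could be carried by rare configurations, which we prevent by the choice of $G$. It could also be carried by many short chords gathered near one point, which we handle in Section~\ref{sec:scales}.

\subsection{An inequality for one interval}
Let $J=[i_0,i_0+\ell]$. Map the legs to the circle $\mathbb R/\Z$ by $\phi(i)=(i-i_0)/\ell$ for $i\in J$, and $\phi(i)=0$ for all other legs. This map weakly preserves the cyclic order. A chord $a$ divides the boundary into two parts, whose images are closed arcs of lengths $s_a\le\frac12$ and $1-s_a$. We call the first the \emph{short arc} of $a$. Define
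\begin{equation}
N=\sum_as_a(1-s_a),\qquad Y=\sum_as_a^2,\qquad
M=\max_{x\in\mathbb R/\Z}\ \sum_a\big(2s_a-\dist(x,\phi(a))\big)_+ ,
\end{equation}
where $\phi(a)$ is the set of images of the two legs of $a$. We write $N(J)$, $M(J)$ and $s_a^J$ when the interval varies.

A chord splits the half-integers of $J$ into two classes of sizes $\ell s_a$ and $\ell(1-s_a)$, so $S_J=2N(J)$. Moreover $s_a(1-s_a)$ is the variance of the indicator of one class. If $J',J''$ are the two halves of $J$, it follows that
\begin{equation}\label{eq:super}
N(J)\ge\tfrac12\big(N(J')+N(J'')\big).
\end{equation}
From now on $\ell\ge2$ is a power of two. Since $N=\frac14$ when $\ell=2$, \eqref{eq:super} gives $N\ge\frac14$ for every link pattern. The definition of $M$ also shows that, for every $x$,
\begin{equation}\label{eq:cover}
\sum_{a:\ x\,\in\,\text{short arc of }a}s_a\le M .
\end{equation}
Integrating over $x$ gives $Y\le M$.

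\begin{lemma}\label{lem:one}
There are $\varepsilon,z_0\in(0,1)$ and $c>0$, depending only on $\beta$, such that
\[
\E[\zeta/N]\ge c\,\E[1/N],\qquad\text{where}\quad z=M/\sqrt N,\quad \zeta=z^{1-\varepsilon}\one_{\{z\ge z_0\}} .
\]
\end{lemma}

\begin{proof}
In this proof $C$ denotes absolute constants. We use \eqref{eq:link} with
\[
f(i,j)=\sin2\pi\big(\phi(j)-\phi(i)\big),\qquad G=\frac{\max(1,z)^{-\varepsilon}}{N(N+Y^2)} .
\]

\emph{The left-hand side.} A chord with both legs in $J$ and $|i-j|\le\ell/4$ has $-\delta f=\frac12\sin2\pi s_a\ge2s_a$. Any other chord has $|\delta f|\le2\pi s_a$, and its short arc contains one of the points $0,\frac14,\frac12,\frac34$. By \eqref{eq:cover},
\begin{equation}\label{eq:lhs}
-\sum_{\{i,j\}\in\pi}\delta(i,j)f(i,j)\ge2N-CM .
\end{equation}

\emph{One crossing pair.} Name its chords $a$ and $b$ so that $s_b\le s_a$. One leg of $a$ lies in the short arc of $b$. Either uncrossing therefore moves one end of $a$ by at most $s_b$ along the circle, and replaces $b$ by a chord whose short arc has length at most $s_b$. Writing $\Delta$ for the resulting change, we get
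\begin{equation}\label{eq:changes}
|\Delta N|\le2s_b,\qquad|\Delta Y|\le4s_as_b,\qquad|\Delta M|\le5s_b,\qquad |f'|,|f''|\le6\pi s_a .
\end{equation}
The four legs cut the circle into consecutive arcs of lengths $l_1,\dots,l_4$ with sum $1$, which we label so that $l_2+l_3=s_b$. Then $l_1+l_2\in\{s_a,1-s_a\}$, and $l_1+l_3$ is within $2s_a$ of an integer. Hence
\begin{equation}\label{eq:sines}
|f'+f''|=\Big|\sum_{m=1}^4\sin2\pi l_m\Big|
=4\,\big|\sin\pi(l_1+l_2)\,\sin\pi(l_2+l_3)\,\sin\pi(l_1+l_3)\big|\le Cs_a^2s_b .
\end{equation}

The function $G$ is a product of powers of $\sqrt N$, $\sqrt{N+Y^2}$ and $\max(\sqrt N,M)$, the last with exponent $-\varepsilon$. These three quantities are always at least $\frac12$, and they change by bounded amounts. They therefore change by bounded factors. Also $|\Delta(N+Y^2)|\le Cs_b(1+Ys_a)$ and $|\Delta\max(\sqrt N,M)|\le5s_b$ by \eqref{eq:changes}. It follows that
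\begin{equation}\label{eq:dG}
|\Delta G|\le C\,G\,s_b\Big(\frac1N+\frac{Ys_a}{N+Y^2}+\frac\varepsilon M\Big).
\end{equation}

\emph{The right-hand side.} For fixed $a$, the sum of $s_b$ over the chords $b$ crossing $a$ is at most $2M$, by \eqref{eq:cover}. Also $\sum_as_a\le2N$. By \eqref{eq:changes}--\eqref{eq:dG}, the sum on the right of \eqref{eq:link} is at most
\[
CGM\sum_a\Big(s_a^2+\frac{s_a}N+\frac{Ys_a^2}{N+Y^2}+\frac{\varepsilon s_a}M\Big)\le CG\,(YM+M+\varepsilon N).
\]
We compare this with \eqref{eq:lhs}, and fix $\varepsilon$ small enough in terms of $2-\beta$ to absorb the last term. This gives a constant $B\ge1$, depending only on $\beta$, with
\begin{equation}\label{eq:key}
\E[GN]\le B\,\E\big[GM(1+Y)\big].
\end{equation}

Since $N\ge\frac14$, we have $\sqrt N(1+Y)\le3(N+Y^2)$. Thus $GM(1+Y)\le3\min(z,z^{1-\varepsilon})/N$. If $z\le1$, then $Y^2\le M^2\le N$ and $GN\ge1/(2N)$. With $z_0=1/(12B)$, inequality \eqref{eq:key} yields
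\[
\tfrac12\,\E\big[\one_{\{z<z_0\}}/N\big]\le\tfrac14\,\E\big[\one_{\{z<z_0\}}/N\big]+3B\,\E[\zeta/N].
\]
Together with $\one_{\{z\ge z_0\}}\le\zeta/z_0$, this proves the lemma.
\end{proof}

\subsection{Summation over scales}\label{sec:scales}
The next lemma is deterministic. It says that large values of $z$ on subintervals must be paid for in entropy. We write $I\preceq J$ if $I$ is a dyadic subinterval of $J$, possibly $J$ itself.

\begin{lemma}\label{lem:scales}
There is a constant $C$, depending only on $\varepsilon$ and $z_0$, such that for every link pattern
\begin{equation}
T(J):=\frac1{|J|}\sum_{I\preceq J,\ |I|\ge2}|I|\sqrt{N(I)}\,\zeta(I)\le C\,N(J).
\end{equation}
\end{lemma}

\begin{proof}
Put $t_a^I=|I|s_a^I$. This is the size of the smaller of the two classes into which $a$ splits the half-integers of $I$. So it is an integer, and $t_a^I\le t_a^J$ for $I\preceq J$. For $I\preceq J$ with $|I|\ge1$ define
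\[
\mu(I)=|I|\cdot\#\big\{\text{legs }i\in J:\ \dist(i,I)\le3|I|,\ \text{and the chord $a$ of $i$ has }t_a^J>|I|/2\big\}.
\]
A leg is counted by at most eight intervals of each length, and only for lengths below $2t_a^J$. Therefore
\begin{equation}\label{eq:mass}
\sum_{I\preceq J}\mu(I)\le64\sum_at_a^J\le128\,|J|\,N(J).
\end{equation}

A \emph{chain} from $I$ is a sequence of intervals that starts at $I$, passes at each step to one of the two halves, and stops at length one. Let $H(I)$ be the largest sum of $\mu$ along a chain from $I$. We claim that
\begin{equation}\label{eq:MH}
|I|\,M(I)\le6H(I)\qquad(|I|\ge2).
\end{equation}
Let $x\in I$ represent a point where the maximum defining $M(I)$ is attained. Fix three chains from $I$, leading to $x$ and to the two endpoints of $I$. Suppose that a chord $a$ contributes to the maximum, and put $t=t_a^I\ge1$. Its contribution to $|I|M(I)$ is at most $2t$. It has a leg $i\in I$, and on the circle of length $|I|$ this leg is within $3t$ of $x$. On the line, $i$ is then within $3t$ of $x$ or of an endpoint of $I$. The corresponding chain contains an interval $I'$ with $t\le|I'|<2t$, and $i$ contributes $|I'|\ge t$ to $\mu(I')$. Summing over $a$ proves \eqref{eq:MH}.

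Now link each interval of length at least two to one of its halves, choosing a half with the larger value of $H$. This partitions the dyadic subintervals of $J$ into chains. Let $\Gamma$ be one of them, and let $m=\sum_{I\in\Gamma}\mu(I)$. Then $H(I)\le m$ for all $I\in\Gamma$. With $\lambda(I)=|I|\sqrt{N(I)}$, inequality \eqref{eq:MH} gives $z(I)\le6m/\lambda(I)$, and so
\[
\lambda(I)\zeta(I)\le(6m)^{1-\varepsilon}\lambda(I)^\varepsilon\,\one_{\{\lambda(I)\le6m/z_0\}} .
\]
By \eqref{eq:super}, $\lambda$ increases by a factor of at least $\sqrt2$ at each step up the chain. The sum over $I\in\Gamma$ is therefore bounded by a geometric series, and is at most a constant times $m$. Summing over $\Gamma$ and using \eqref{eq:mass} completes the proof.
\end{proof}

\subsection{Growth of the entropy}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Constants now depend on $\beta$. Let $|J|=2^k$, and put $\hat N=N+T$. By Lemma~\ref{lem:scales} we have $N\le\hat N\le CN$ on every dyadic interval. If $|I|\ge4$ and $I$ has halves $I',I''$, then \eqref{eq:super} and the definition of $T$ give
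\[
\tfrac12\big(\hat N(I')+\hat N(I'')\big)\le\hat N(I)-\sqrt{N(I)}\,\zeta(I).
\]
The function $y\mapsto y^{-1/2}$ is decreasing and convex, so
\[
\tfrac12\big(\hat N(I')^{-1/2}+\hat N(I'')^{-1/2}\big)
\ge\hat N(I)^{-1/2}+\frac{\sqrt{N(I)}\,\zeta(I)}{2\hat N(I)^{3/2}}
\ge\hat N(I)^{-1/2}+c\,\frac{\zeta(I)}{N(I)} .
\]
Let $y_j$ be the average of $\E[\hat N(I)^{-1/2}]$ over the intervals $I\preceq J$ of length $2^j$. By Lemma~\ref{lem:one}, the bound $1/N\ge1/\hat N$ and Jensen's inequality,
\[
y_{j-1}\ge y_j+c\,y_j^2\qquad(2\le j\le k).
\]
Since $y_j\le2$, this implies $1/y_j\ge1/y_{j-1}+c/(1+2c)$. Hence $y_k\le C/k$, which gives \eqref{eq:main}. A general interval $J$ contains an interval $J'$ whose length is a power of two greater than $|J|/2$, and $S_J\ge S_{J'}/4$ by \eqref{eq:S}. The last two assertions of the theorem follow from the inequalities of Markov and Jensen.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
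(a) A chord with $s_a>0$ has a leg $i\in J$, and $\ell s_a\le\min(D_i,\ell)$. Thus $\E S_J\le2\sum_{r=1}^\ell K_J(r)/r$, and Theorem~\ref{thm:main} gives both bounds.

(b) A loop with $|w|=k+\frac12$ crosses the half-line going up from $o$, parallel to the columns, at least $k$ times. It does so at most once in each row, so it reaches the $k$th row above $o$. By \eqref{eq:wind}, the probability in question is at least
\[
\Prob(\cA)+\sum_{k\ge R}p_k\ge\Big(\sum_{k\ge R}q_k^2\Big)^{1/2}.
\]
Laplace's method applied to \eqref{eq:q} gives $q_k\sim2\alpha\,\Gamma(1+\alpha)\,(2k)^{-1-\alpha}$, which proves the claim.
\end{proof}

\subsection{Comparison with field theory}\label{sec:field}
In the sigma model description \cite{JRS,NSSO}, the spanning number at scale $r$ is proportional to a stiffness which grows like $\frac{2-\beta}{2\pi}\log r$. Summing over scales gives an entropy of order $(\log\ell)^2$, so the order in Theorem~\ref{thm:main} should be sharp.

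The same theory predicts that the loop through a given point has size larger than $r$ with probability of order $(\log r)^{-\beta/(2-\beta)}$. A Brownian loop of size $r$ winds around its starting point a number of times of order $\log r$. One therefore expects the winding to exceed $k$ with probability of order $k^{-\beta/(2-\beta)}$. This agrees with \eqref{eq:q}, for which
\[
\sum_{j\ge k}q_j=\alpha\int_0^1v^{\alpha-1}\Big(\frac{1-v}{1+v}\Big)^kdv\sim\Gamma(1+\alpha)\,(2k)^{-\alpha}.
\]

\section{Conclusion}
We have shown that, for every $0\le\beta<2$, the solvable intersecting loop model has an unbounded spanning number and an entropy of order at least $(\log\ell)^2$. It therefore does not behave like a Coulomb gas, which confirms the central qualitative prediction of \cite{JRS} on the solvable line. The sigma model exponent $\beta/(2-\beta)$ appears directly on the lattice, as the local exponent of the differential equation \eqref{eq:ode} at $x=1$.

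Several questions remain. Relation \eqref{eq:link} sees pairs of chords that cross but not pairs that are nested, and a matching upper bound on the entropy would require control of the latter. A proof that $\Prob(\cA)\to0$ for general $\beta$ would make \eqref{eq:q} the unconditional limiting law. Finally, for weights other than \eqref{eq:weights} the self-crossings no longer cancel, and a further idea will be needed to treat them.

\appendix
\section{Results for small sizes}
We record two checks of the signs and normalisations in Section~\ref{sec:exact}. All weights are unnormalised.

\subsection{One tile}
Let $G$ be the indicator of the pattern $(WN)(SE)$, and let $f(S,E)=f(N,W)=1$. We have $\delta(S,E)=\delta(N,W)=-u/2$, so the left-hand side of \eqref{eq:link} is $(2-\beta)u(1-u)$. The right-hand side is twice the weight of a crossing, which is the same.

\subsection{Four tiles}
In a $2\times2$ array the only possible loop surrounds the central vertex, so $F=p_0=\beta u^2(1-u)^2$. We have $\nu=1$ precisely when one of the four mirrors of this loop is replaced by a crossing, and $\nu=0$ otherwise. Hence
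\[
a(x)=(1-\beta/2)\,u^3(1-u)^3\Big(\frac2u+\frac2{1-u}\Big)=(2-\beta)\,u^2(1-u)^2 ,
\]
and $(2-\beta)F=\beta a$, as required by \eqref{eq:pre}.

\end{document}
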